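\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tB}{\widetilde{B}}

\begin{document}

\title[sharp Bernstein theorem and boundary regularity]{A sharp Bernstein theorem and boundary regularity for anisotropic minimizing hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an anisotropic minimizing hypersurface bounded by a plane of codimension two is flat if it misses a wedge, however thin, along that plane. This extends the half-space theorem of Du-Mooney-Yang-Zhu for graphs, and half of Enneper's surface shows that it is sharp. The local form of the argument extends the Hardt-Simon boundary regularity theorem to all smooth uniformly elliptic integrands, in every dimension.
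\end{abstract}
\maketitle

\section{Introduction}

This paper is about hypersurfaces with boundary that minimize an anisotropic area. Du-Mooney-Yang-Zhu \cite{DMYZ} proved that an anisotropic minimal graph over a half-space, or over any convex domain other than $\R^n$, is flat if its boundary data are linear. We remove the assumption that the hypersurface is a graph, and we replace the half-space by the complement of an arbitrarily thin wedge. By localizing the argument we also prove that anisotropic minimizers are regular at every point of a $C^{1,\alpha}$ boundary.

To state the results, let $n\geq 2$ and let $F(x,\nu)$ be positively one-homogeneous in $\nu\in\R^{n+1}$, smooth and positive for $\nu\neq0$, with $D^2_\nu F(x,\nu)$ positive definite on $\nu^\perp$. No evenness is assumed. When $F$ does not depend on $x$ we call it $\Phi$. Up to a linear term, which does not affect minimizers, these $\Phi$ are the integrands of \cite{DMYZ}. A locally integral $n$-current $T$ with unit normal $\nu_T$ is an \emph{$F$-minimizer} if
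\begin{equation}\label{Energy}
A_F(T):=\int F(x,\nu_T)\,d\|T\|
\end{equation}
cannot be decreased by adding a compactly supported integral cycle to $T$. We write points of $\R^{n+1}$ as $x=(y,t,s)\in\R^{n-1}\times\R\times\R$, and we set $t+is=re^{i\theta}$ and $\Gamma_0=\{r=0\}$. A \emph{wedge} is a set $\{|\theta-\theta_0|<\epsilon\}$ with $\epsilon>0$.

\begin{thm}\label{main}
Let $T$ be a $\Phi$-minimizer in $\R^{n+1}$ with $\partial T=\cur{\Gamma_0}$.
\begin{enumerate}[(i)]
\item If $\spt T$ misses a wedge, then $T$ is flat: it is the sum of a half-hyperplane and a locally finite, possibly empty, family of hyperplanes parallel to it, all with the same orientation.
\item If the ratio $\|T\|(B_R)/(|B_1^n|R^n)$ has a finite lower limit as $R\to\infty$, then it converges to $k+\frac12$ for an integer $k\geq0$, and
$$R^{-1}T\to\cur{H}+k\cur{P},$$
where $H$ is a half-hyperplane and $P\supset H$ is a hyperplane with the same orientation. If $k=0$, then $T=\cur{H}$. In particular, $T$ is a half-hyperplane whenever the lower limit is less than $3/2$.
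\end{enumerate}
\end{thm}

Both parts are sharp, already for the area. The sums in (i) are calibrated, so they do occur. Half of Enneper's surface is bounded by a line and minimizes area \cite{W2}. It misses an open half-plane bounded by that line, and its density at infinity is $3/2$. The half-helicoid shows that the growth assumption in (ii) is needed (see \cite[Example 1.3]{EW}). Products with $\R^{n-2}$ give examples in all dimensions.

Over the remaining convex domains the graph assumption can be dropped too.

\begin{thm}\label{convex}
Let $\Omega\subset\R^n$ be a convex domain that is neither $\R^n$ nor a half-space, and let $L$ be affine. If $\cur{\operatorname{graph}L|_\Omega}+\partial\cur{g}$ is a $\Phi$-minimizer, where $g\in BV_{loc}(\R^{n+1};\mathbb{Z})$ vanishes outside $\Omega\times\R$, then $g=0$.
\end{thm}

The graphs considered in \cite{DMYZ} are minimizers (Lemma \ref{Graphs}), so Theorems \ref{main}(i) and \ref{convex} contain the main theorem of that paper. Our last result is the local counterpart of Theorem \ref{main}.

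\begin{thm}\label{reg}
Let $T$ be an $F$-minimizer in an open subset of $\R^{n+1}$ with $\partial T=\cur{\Gamma}$, where $\Gamma$ is an embedded oriented $(n-1)$-dimensional submanifold of class $C^{1,\alpha}$, $0<\alpha<1$. Then in a neighborhood of each point of $\Gamma$ one of the following holds.
\begin{enumerate}[(A)]
\item $T=\cur{M}$, where $M$ is an embedded $C^{1,\alpha}$ hypersurface with boundary $\Gamma$, smooth away from $\Gamma$.
\item $T=\cur{M}+k\cur{\Sigma}$, where $k\geq1$, $\Sigma$ is a smooth embedded hypersurface containing $\Gamma$, and $M$ is one side of $\Gamma$ in $\Sigma$, with the same orientation.
\end{enumerate}
\end{thm}

There is no restriction on the dimension, although anisotropic minimizers can have interior singularities when $n\geq3$ \cite{Mo} and entire anisotropic minimal graphs can be nonlinear when $n\geq4$ \cite{MY}.

For the area functional, Theorem \ref{reg} is the theorem of Hardt-Simon \cite{HS}, and Theorem \ref{convex} and the half-space theorem are due to Edelen-Wang \cite{EW}. The arguments in \cite{HS}, and in the half-space case of \cite{EW}, rely on the monotonicity formula, which general integrands do not have \cite{All}. In the anisotropic setting, boundary regularity was known at points with a supporting hyperplane (Hardt \cite{H}) and at points of density close to $1/2$ (Lin \cite{L}, Duzaar-Steffen \cite{DS}). The closest earlier work is by Novack-Resende \cite{NR}. They show that at each boundary point \emph{some} sequence of blow-ups has a flat limit, and they leave full boundary regularity as an open problem \cite[Remark 1.4]{NR}. Their theorem allows almost-minimizers and rougher data, which we do not treat. Half-space theorems for minimizers without boundary and for graphs with free boundary are proved in \cite{Y} and \cite{WWXZ}.

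We study $T$ through the angle $\theta$, an idea that goes back to \cite{HS}. The bound on the angle (Lemma \ref{Winding}) is a quantitative version of one in \cite{NR}, and the use of a Hopf lemma and repeated rescaling to find half-hyperplanes in the limits follows \cite{DMYZ} and \cite{NR}. Two things are new. The first is that the limiting oscillation of $\theta$ is a multiple of $2\pi$ and determines the tangent cone. The second replaces the monotonicity formula. We run Krylov's boundary oscillation argument \cite{K} simultaneously on the two sheets of $T$ with extremal angle, and the gap between these sheets enters the iteration with a favorable sign (see \eqref{Key}). The gap then decays faster than a positive solution of an elliptic equation can, so it vanishes.

\vspace{5mm}

Section \ref{Prelim} collects the interior theory, lifts $T$ to the universal cover of the complement of its boundary, and bounds the angle. Section \ref{Proof} proves Theorems \ref{main} and \ref{convex}, and Section \ref{Boundary} proves Theorem \ref{reg}.

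\section{Preliminaries}\label{Prelim}

\subsection{Anisotropic Minimizers}
We identify $T$ with the vector measure $\nu_T\|T\|$. For an integer-valued $BV$ function $g$ the current $\partial\cur{g}$ is then $-Dg$, and in a ball every cycle has this form \cite[4.5.17]{Fed}. A set $E$ is a minimizer if $\partial\cur{E}$ is. We always take such sets to be open, with $\partial E=\spt\partial\cur{E}$. Affine maps and changes of orientation send minimizers to minimizers of other integrands in our class.

We call $T'$ a \emph{part} of $T$ if $\|T\|=\|T'\|+\|T-T'\|$. In that case $A_F(T)=A_F(T')+A_F(T-T')$. Since $A_F$ is subadditive, \emph{every part of a minimizer is a minimizer}. By the coarea formula, each $\partial\cur{\{g\geq i\}}$ is a part of $\partial\cur{g}$.

We need three standard interior results. For the first two see \cite[Lemma 2.8, Theorem 2.9]{DM}. The third is \cite[Part I, Theorem 1.2]{SSA} combined with Schauder estimates.
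\begin{enumerate}[(F1)]
\item If $E$ is a minimizer in $B_{2\rho}(p)$ and $p\in\partial E$, then $\mathcal{H}^n(\partial^*E\cap B_\rho(p))\geq c\rho^n$, where $c>0$ depends only on $n$ and the upper and lower bounds for $F$. Moreover $\mathcal{H}^n(\partial E\setminus\partial^*E)=0$.
\item If $E_j$ are $F_j$-minimizers and $F_j\to\Phi$ locally uniformly, then a subsequence converges in $L^1_{loc}$ to a $\Phi$-minimizer $E$, and the boundaries converge locally in the Hausdorff sense.
\item If in addition $F_j\to\Phi$ smoothly and $E=\{s<0\}$ near a compact subset of $\{s=0\}$, then in a fixed neighborhood of that subset, and for $j$ large, $E_j$ is the subgraph of a smooth function $w_j$, and $w_j\to0$ smoothly.
\end{enumerate}

\subsection{Graphs as Minimizers}
The next lemma is used only to compare our results with \cite{DMYZ}. For the area it is proved in \cite{EW}.

\begin{lem}\label{Graphs}
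Let $\Omega\subset\R^n$ be a convex domain, and let $u\in C^\infty(\Omega)\cap C(\overline\Omega)$ agree with an affine function $L$ on $\partial\Omega$. If the graph $T$ of $u$ is a critical point of $A_\Phi$, then it is a $\Phi$-minimizer in $\R^{n+1}$.
\end{lem}
\begin{proof}
Extend $\xi=\nabla\Phi(\nu_T)$ vertically to $\Omega\times\R$. Then $\operatorname{div}\xi=0$ and $\xi\cdot w\leq\Phi(w)$ for all $w$, with equality for $w=\nu_T$. Let $Z=\Omega'\times\R$ with $\Omega'\subset\subset\Omega$ convex. The divergence theorem on the part of $Z\cap B_R$ below the graph bounds the area of $T$ in $Z\cap B_R$ by $CR^n$. Thus $T$ has locally finite mass, and $T=\cur{\operatorname{graph}L|_\Omega}+\partial\cur{g}$ with $g=\chi_{\{s<u\}}-\chi_{\{s<L\}}$ in $\Omega\times\R$ and $g=0$ elsewhere.

Let $\phi\in BV(\R^{n+1};\mathbb{Z})$ have compact support, and choose $Z$ with $|D\phi|(\partial Z)=0$. Computing energies in a large ball, we have
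$$A_\Phi(T;Z)-A_\Phi(T+\partial\cur{\phi};Z)\leq\int_{\partial Z}\phi\,\xi\cdot\nu_Z\leq\int_{\partial Z}\Phi(\phi\,\nu_Z)\leq A_\Phi(\partial\cur{\phi};Z^c).$$
The last inequality follows by applying to the level sets of $\phi$ the fact that intersecting a bounded set with a convex set does not increase anisotropic perimeter. Now let $\Omega'$ increase to $\Omega$, and recall that $T$ has no mass outside $\Omega\times\R$.
\end{proof}

\subsection{Maximum Principle}
Fix $\alpha\in(0,1)$ and $\Lambda\geq1$. We say that a relatively closed subset $S$ of an open set \emph{satisfies $(M_\kappa)$} if the following holds. Whenever $f$ is $C^2$, $f|_S$ has a local maximum at $p$, $\nabla f(p)\neq0$, and $D^2f(p)\geq-mI$ with $m\geq0$, we have at $p$ that
\begin{equation}\label{MP}
D^2f(v,v)\leq\Lambda m+\kappa r^{\alpha-1}|\nabla f|\quad\text{for all unit vectors }v\perp\nabla f.
\end{equation}
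When $\kappa>0$ we use this only away from $\Gamma_0$.

\begin{lem}\label{Visc}
Assume that for $|\nu|=1$ the eigenvalues of $D^2_\nu F$ on $\nu^\perp$ lie in $[\lambda,\lambda^{-1}]$, and that $|\sum_i\partial_{x_i}\partial_{\nu_i}F|\leq\lambda\kappa r^{\alpha-1}$. If $E$ is an $F$-minimizer, then $\partial E$ satisfies $(M_\kappa)$ with $\Lambda=n\lambda^{-2}$.
\end{lem}
\begin{proof}
Suppose that \eqref{MP} fails, with $f(p)=0$. Subtracting $|x-p|^4$ from $f$, and passing to the complement of $E$ and to $F(x,-\nu)$ if necessary, we may assume that $\overline{E}\cap\{f\geq0\}=\{p\}$ near $p$. The field $\xi=\nabla_\nu F(x,\nabla f)$ satisfies
$$|\nabla f|\operatorname{div}\xi\geq\lambda D^2f(v,v)-n\lambda^{-1}m-\lambda\kappa r^{\alpha-1}|\nabla f|>0\quad\text{at }p.$$
For almost every small $\epsilon>0$, the portion $G$ of $E\cap\{f>-\epsilon\}$ near $p$ therefore satisfies
$$0<\int_G\operatorname{div}\xi\leq\int_{\partial^*E\cap\{f>-\epsilon\}}F(x,\nu_E)-\int_{E\cap\{f=-\epsilon\}}F\Big(x,\frac{\nabla f}{|\nabla f|}\Big).$$
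This says that $E\setminus G$ has less energy than $E$, a contradiction.
\end{proof}

We will use the strong maximum principle in the following form. Its first step is classical (compare \cite[Lemma 2.13]{DM}), and the removal of the hyperplane in its second step also appears in \cite{Y}.

\begin{lem}\label{Touch}
Let $E$ be a $\Phi$-minimizer near $p\in\partial E$. If near $p$ the set $\partial E$ lies on one side of a hyperplane $P\ni p$, then near $p$ the set $E$ is a half-space bounded by $P$.
\end{lem}
\begin{proof}
We may assume that $P=\{s=0\}$ and $E\subset\{s<0\}$ near $p$. Write $x'=(y,t)$. If $\partial E$ contains no neighborhood of $p$ in $P$, there is a small open disk $\{|x'-q|<\rho\}\subset P$ near $p$ that misses $\partial E$ and whose boundary meets $\partial E$. For $\epsilon$ small, the maximum of
$$f=s+\epsilon\big(|x'-q|^{-\ell}-\rho^{-\ell}\big)\quad\text{on}\quad\partial E\cap\{\rho/2\leq|x'-q|\leq2\rho,\ |s|\leq\rho\}$$
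is nonnegative, hence interior. Take $v$ in the span of $x'-q$ and $e_{n+1}$, and $m=\epsilon\ell|x'-q|^{-\ell-2}$. Then $D^2f(v,v)\geq(\ell+1)m/2$, which violates $(M_0)$ when $\ell>2\Lambda$. So $P\subset\partial E$ near $p$.

By (F1), $\cur{P}$ is then a part of $\partial\cur{E}$ near $p$. The remaining part is the boundary of $E'=E\cup\{s\geq0\}$. Thus $E'$ is a minimizer whose boundary lies in $\{s\leq0\}$ and has no mass on $P$. The first step and (F1), applied to $E'$, show that $p\notin\partial E'$. Hence $E=\{s<0\}$ near $p$.
\end{proof}

\subsection{Unwinding}\label{Unwind}
We first flatten the boundary in Theorem \ref{reg}. Near a given point, taken to be the origin, write $\Gamma=\{(y,\gamma(y))\}$ with $\gamma(0)=0$ and $D\gamma(0)=0$. With $\chi$ an even mollifier on $\R^{n-1}$, let
$$\Psi(x)=x+\Big(0,\int\gamma(y+rw)\chi(w)\,dw\Big).$$
Near the origin $\Psi$ is a $C^{1,\alpha}$ diffeomorphism that maps $\Gamma_0$ to $\Gamma$, and $D\Psi(0)=I$. It is smooth off $\Gamma_0$, and $|D^m\Psi|\leq C_mr^{1+\alpha-m}$ for $m\geq2$, because the mollification reproduces affine functions. The pull-back of $T$ minimizes the integrand $F(\Psi(x),\operatorname{cof}D\Psi(x)\,\nu)$, which we again call $F$. After a dilation, $T$ is a minimizer of finite mass in $B_1$ with $\partial T=\cur{\Gamma_0}$. The new $F$ is continuous, uniformly elliptic and smooth off $\Gamma_0$, and
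\begin{equation}\label{Standard}
|D_x^mD_\nu^lF(x,\nu)|\leq C_{m,l}\,r^{\alpha-m}\quad\text{for }m\geq1,\ l\geq0,\ |\nu|=1.
\end{equation}
We say that such a $T$ is in \emph{standard position}, and we set $\Phi=F(0,\cdot)$. A subscript $\rho$ denotes dilation by $\rho^{-1}$. The current $T_\rho$ minimizes $F(\rho\,\cdot,\cdot)$, which satisfies the hypothesis of Lemma \ref{Visc} with $\kappa=C\rho^\alpha$. As $\rho\to0$ these integrands converge to $\Phi$ locally uniformly, and smoothly off $\Gamma_0$.

Now let $T$ be a minimizer in $B_R$, $R\leq\infty$, with $\partial T=\cur{\Gamma_0}$. Let $\tB_R$ be the universal cover of $B_R\setminus\Gamma_0$, with coordinates $(y,r,\theta)$, $\theta\in\R$, and let $\tau$ be the shift $\theta\mapsto\theta+2\pi$. We write $H_a$ both for $\{\theta=a\}$ and for its projection, with normal in the direction of increasing $\theta$. We orient $\Gamma_0$ so that $\partial\cur{H_a}=\cur{\Gamma_0}$. Then $T=\cur{H_0}+\partial\cur{g}$ for some integer-valued $g$. On $\tB_R$ define
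$$N=g-\lceil\theta/2\pi\rceil,\qquad E=\{N\geq0\}.$$
We call $E$ the \emph{unwinding} of $T$. It is determined up to a power of $\tau$. The lift of $T$ is $-DN$, and $N\circ\tau=N-1$, so $\{N\geq j\}=\tau^{-j}E$. This and the coarea formula give the following properties.
\begin{enumerate}[(U1)]
\item $\tau^{-1}E\subset E$, and $\partial E$ meets every $\tB_\rho$.
\item $T$ is the projection of $\partial\cur{E}$, without cancellation. Thus $E$ is a minimizer in every ball that projects injectively, and the projection of any Borel piece of $\partial\cur{E}$ is a part of $T$. By (F1), $\spt T\setminus\Gamma_0$ is the projection of $\partial E$.
\item If $a\leq\theta\leq b$ on $\partial E\cap\tB_\rho$, then $\{\theta<a\}\subset E\subset\{\theta<b\}$ in $\tB_\rho$, and $|g|\leq C(a,b)$ in $B_\rho$. Conversely, a bound on $g$ gives a bound on $\theta|_{\partial E}$.
\end{enumerate}
If $g$ is bounded, replacing it by $0$ in a ball gives
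\begin{equation}\label{Mass}
\|T\|(B_\rho(p))\leq C(1+\sup|g|)\rho^n.
\end{equation}
So if $T_j$ are $F_j$-minimizers with boundary $\Gamma_0$, the $g_j$ are uniformly bounded, and $F_j\to\Phi$ locally uniformly, then a subsequence of the $g_j$ converges in $L^1_{loc}$. The limit current is a $\Phi$-minimizer, by the usual gluing of competitors along a good sphere, and the unwindings converge as in (F2).

\subsection{Angle Estimate}
We now show that a mass bound limits how many times $T$ can turn around its boundary.

\begin{lem}\label{Winding}
Let $T$ be in standard position, with $\|T\|(B_1)\leq\mu$ and unwinding $E$. Then the oscillation of $\theta$ on $\partial E\cap\tB_{1/4}$ is bounded by a constant depending only on $n$, $\mu$, $\alpha$ and the bounds for $F$.
\end{lem}
\begin{proof}
For $\epsilon>0$ small let $U_\epsilon=\{|y|\leq1/2,\ \epsilon\leq r\leq1/2\}\subset\tB_1$, and let $V_j=U_\epsilon\cap\{2\pi j\leq\theta\leq2\pi(j+1)\}$. By (F1) and (U2), $\partial E$ meets at most $C\mu\epsilon^{-n}$ of the $V_j$. If it misses $V_j$, then $V_j$ lies in $E$ or outside $\overline{E}$. By (U1), $\partial E$ then misses all $V_i$ with $i\leq j$, or all $V_i$ with $i\geq j$. Hence $\theta(\partial E\cap U_\epsilon)$ lies in an interval $I_\epsilon$ of length at most $C\mu\epsilon^{-n}$. In particular $\partial E\cap U_\epsilon$ is compact for every $\epsilon$.

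Fix $\epsilon$ small, to be chosen. Suppose that $p=(y_0,r_0,\theta_0+\pi)\in\partial E\cap\tB_{1/4}$ with $\theta_0>\sup I_\epsilon$. On the set
$$Z=\partial E\cap\{|y-y_0|\leq1/4,\ r\leq1/2,\ \theta\geq\theta_0\}$$
we have $r<\epsilon$. With $\beta=\alpha/2$, consider
$$f=r^{1+\beta}-r\cos(\theta-\theta_0)-|y-y_0|^2.$$
Then $f(p)>0$, and $f\leq0$ at the points of $Z$ where $\theta=\theta_0$ or $|y-y_0|=1/4$. Since $f\leq2r$, the sets $Z\cap\{f\geq\delta\}$ with $\delta>0$ are compact. So $f|_{\partial E}$ has a local maximum at a point of $Z$. There $0<|\nabla f|\leq3$ and $D^2f\geq-2I$. Taking $v$ in the $(t,s)$-plane in \eqref{MP} gives
$$\beta r^{\beta-1}\leq2\Lambda+3\kappa r^{\alpha-1}.$$
This is false for $r<\epsilon$ if $\epsilon(\alpha,\Lambda,\kappa)$ is small. Thus $\theta\leq\sup I_\epsilon+\pi$ on $\partial E\cap\tB_{1/4}$. The lower bound is symmetric.
\end{proof}

\section{Proof of the Bernstein Theorems}\label{Proof}

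We begin with some notation. For an unwinding $E$ we let
$$\Theta^+(\rho)=\sup_{\partial E\cap\tB_\rho}\theta,\qquad\Theta^-(\rho)=\inf_{\partial E\cap\tB_\rho}\theta.$$
These are monotone in $\rho$. We fix $\sigma=\alpha/(256\Lambda)$, and we let $K$ be the subset $\{|y|\leq1/2,\ \sigma\leq r\leq2\sigma\}$ of $\tB_1$.

The first lemma is a quantitative Hopf lemma for the angle. It also holds with $\theta$ replaced by $-\theta$.

\begin{lem}\label{Hopf}
Let $S\subset\tB_1$ satisfy $(M_\kappa)$, and let $0\leq\eta\leq1$. If $\theta\leq a$ on $S$ and $\theta\leq a-\eta$ on $S\cap K$, then
$$\theta\leq a-\frac{\sigma\eta}{2}+\frac{4\kappa}{\alpha}\quad\text{on }S\cap\tB_\sigma.$$
\end{lem}
\begin{proof}
We may take $a=0$, and assume that $\epsilon:=\sigma\eta>8\kappa/\alpha$, since otherwise there is nothing to prove. Identify $\{|\theta|<\pi/2\}$ with $\{t>0\}$. For $|y_0|<\sigma$ let
$$f=s+\epsilon\big(t+t^{1+\alpha}-32\sigma|y-y_0|^2\big),$$
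$$Q=\{|y-y_0|\leq1/4,\ 0<t\leq\sigma,\ -1/4\leq s\leq0\}.$$
We claim that $f\leq0$ on $S\cap Q$. This is clear where $|y-y_0|=1/4$ or $s=-1/4$. At points of $S\cap Q$ with $t=\sigma$ we have $s\leq-\epsilon$: by hypothesis if $r\leq2\sigma$, and trivially if $r>2\sigma$. So $f<0$ there too. Also $f\leq2\epsilon t$ in $Q$. Thus, if the claim fails, $f|_S$ has a local maximum in $Q$. At that point $D^2f\geq-64\sigma\epsilon I$, $|f_t|\leq1$ and $|\nabla f|\leq2$. Taking $v$ in the $(t,s)$-plane in \eqref{MP}, and using $t\leq r$ and $t\leq1$, we get
$$\tfrac12\alpha\epsilon\,t^{\alpha-1}\leq64\Lambda\sigma\epsilon+2\kappa t^{\alpha-1}\leq\big(\tfrac14\alpha\epsilon+2\kappa\big)t^{\alpha-1}.$$
This contradicts $\epsilon>8\kappa/\alpha$ and proves the claim. Setting $y=y_0$, we find that $s\leq-\epsilon t$ on $S\cap\tB_\sigma\cap\{\theta>-\pi/2\}$. Hence $\theta\leq-\arctan\epsilon\leq-\epsilon/2$ on $S\cap\tB_\sigma$.
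\end{proof}

Lemma \ref{Hopf} has the following immediate consequence, and its analogue for infima.
\begin{enumerate}[(T)]
\item Let $S_j$ satisfy $(M_{\kappa_j})$ with $\kappa_j\to0$. If the suprema of $\theta$ over $S_j\cap\tB_1$ and over $S_j\cap\tB_\sigma$ both tend to $a\in\R$, then along a subsequence there are $p_j\in S_j\cap K$ that converge to a point of $H_a$.
\end{enumerate}

Next we classify the minimizers whose extremal angles are attained.

\begin{lem}\label{Rigid}
Let $T$ be a $\Phi$-minimizer in $\R^{n+1}$ with $\partial T=\cur{\Gamma_0}$ and unwinding $E$. Assume that $\partial E\subset\{a\leq\theta\leq b\}$ and that $\partial E$ meets both $H_a$ and $H_b$. Then $b-a=2\pi k$ for an integer $k\geq0$, and
$$\partial E=\bigcup_{j=0}^{2k}H_{a+j\pi},\qquad T=(k+1)\cur{H_a}-k\cur{H_{a+\pi}}.$$
\end{lem}
\begin{proof}
Say that $H_c$ is a \emph{positive sheet} of $E$ if $E=\{\theta<c\}$ near $H_c$, and a \emph{negative sheet} if $E=\{\theta>c\}$ near $H_c$. Let $\mathcal{E}$ be the class of all unwindings that satisfy the hypotheses with the given $a$ and $b$. By (U3), Lemma \ref{Touch} and connectedness, $H_a$ and $H_b$ are positive sheets of every member of $\mathcal{E}$. Hence $\mathcal{E}$ is closed under limits of dilations. The case $a=b$ follows from (U3), so assume that $a<b$.

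\emph{Claim.} Suppose that $c\in(a,b]$ and that $H_c$ is a positive sheet of every member of $\mathcal{E}$. Let $E\in\mathcal{E}$, $S=\partial E\cap\{\theta<c\}$ and $c'=\sup_S\theta$. Then $c'<c$, and $c'\equiv a+\pi\equiv b+\pi$ modulo $2\pi$.

The set $S$ is open and closed in $\partial E$, so it satisfies $(M_0)$. By (T), there are $\rho_j\to\infty$ and points $p_j\in S_{\rho_j}$ that converge to some $p\in H_{c'}$. We may assume that $E_{\rho_j}\to E'\in\mathcal{E}$. Let $T'$ be the corresponding current. If $c'=c$, then $E'$ is a half-space near $p$. By (F3), $\partial E_{\rho_j}$ is a single graph near $p$, and this graph must be $H_c$. That contradicts $p_j\in S_{\rho_j}$. So $c'<c$.

It follows that $E$, and hence $E'$, contains $\{c'<\theta<c\}$. Since $p\in\partial E'$, Lemma \ref{Touch} shows that $H_{c'}$ is a negative sheet of $E'$. Let $e$ be $a$ or $b$. By (U2), $e\not\equiv c'$ modulo $2\pi$, and $\cur{H_e}-\cur{H_{c'}}$ is a part of $T'$. This current is therefore a minimizer. It bounds a wedge, and its support lies on one side of a hyperplane containing $\Gamma_0$. By Lemma \ref{Touch} at the origin, the wedge is a half-space. So $c'\equiv e+\pi$, and the claim is proved.

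Taking $c=b$ gives $b-a=2\pi k$. For $E\in\mathcal{E}$ and $0\leq j\leq k$ we have $\tau^{j-k}E\subset E\subset\tau^jE$ by (U1). Both $\tau^{j-k}E$ and $\tau^jE$ have $H_{a+2\pi j}$ as a positive sheet, so $E$ does as well. We can thus apply the claim with $c=a+2\pi j$ for $1\leq j\leq k$. Since $c-2\pi\leq c'<c$, we get $c'=c-\pi$. The same argument with $\theta$ reversed and $E$ replaced by its complement shows that the infimum of $\theta$ on $\partial E\cap\{\theta>c-2\pi\}$ is also $c-\pi$. So in the sector $\{c-2\pi<\theta<c\}$ the set $E$ equals $\{c-\pi<\theta<c\}$. The conclusion follows.
\end{proof}

Note that $(k+1)\cur{H_a}-k\cur{H_{a+\pi}}=\cur{H_a}+k\cur{P}$, where $P$ is the hyperplane that extends $H_a$. We can now identify the tangent cones, both at a boundary point and at infinity.

\begin{prop}\label{Cone}
Assume either that $T$ is in standard position and $\rho\to0$, or that $T$ is a $\Phi$-minimizer in $\R^{n+1}$ with $\partial T=\cur{\Gamma_0}$, $\theta$ is bounded on $\partial E$, and $\rho\to\infty$. Then $\Theta^\pm(\rho)$ have finite limits $\Theta^\pm$, and $\Theta^+-\Theta^-=2\pi k$ for an integer $k\geq0$. Moreover, with $a=\Theta^-$,
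$$T_\rho\to\cur{H_a}+k\cur{P},\qquad\partial E_\rho\to\bigcup_{j=0}^{2k}H_{a+j\pi}.$$
In the second case, $k=0$ implies that $T=\cur{H_a}$.
\end{prop}
\begin{proof}
The limits exist by monotonicity, and in the first case they are finite by Lemma \ref{Winding}. By Section \ref{Unwind}, every sequence of dilations has a subsequence that converges to a $\Phi$-minimizer in $\R^{n+1}$. The boundary of its unwinding lies in $\{\Theta^-\leq\theta\leq\Theta^+\}$, and by (T) it meets $H_{\Theta^-}$ and $H_{\Theta^+}$. Lemma \ref{Rigid} identifies the limit, independently of the sequence. If $k=0$ in the second case, then $\partial E\subset H_a$, and (U3) gives $T=\cur{H_a}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
We start with (ii). Applying Lemma \ref{Winding} to $T_{R_j}$, along a sequence $R_j\to\infty$ on which the ratio is bounded, shows that $\theta$ is bounded on $\partial E$. Proposition \ref{Cone} then gives everything except the convergence of the ratio. Away from $\Gamma_0$ the $2k+1$ sheets of $\partial E_R$ converge smoothly, by (F3). By \eqref{Mass}, the mass of $T_R$ in $B_1\cap\{r<\delta\}$ is at most $C\delta$. So the ratio tends to $k+\frac12$.

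For (i), rotate so that $\spt T$ misses $\{|\theta|<\epsilon\}$. Adding a constant to $g$, we may assume that $g=0$ on $\{-\epsilon<\theta<0\}$ and $g=1$ on $\{0<\theta<\epsilon\}$. Let $G_i=\{g\geq i\}$, and set
$$T^1=\cur{H_0}+\partial\cur{G_1},\qquad T^i=\partial\cur{G_i}\quad(i\neq1).$$
These currents vanish in the wedge, and by the coarea formula $T=\sum_iT^i$ and $\|T\|=\sum_i\|T^i\|$. The unwinding of $T^1$ has its boundary in $\{\epsilon\leq\theta\leq2\pi-\epsilon\}$. So Proposition \ref{Cone} applies to $T^1$ with $2\pi k<2\pi$, and $T^1=\cur{H_a}$ for some $a$.

Suppose that $i\neq1$ and $T^i\neq0$. The minimizer $T^1+T^i$ has bounded angle by (U3), and it is not a half-hyperplane. By Proposition \ref{Cone}, its blow-down is $\cur{H}+k\cur{P}$ with $k\geq1$, and the supports converge to $P$. Every blow-down of $G_i$ then has nonempty boundary contained in $P$, so it is a half-space. By (F3), for a sequence $R\to\infty$ the set $\partial G_i\cap B_R$ is a graph over $P$ whose gradient tends to zero. Hence $\partial G_i$ is a hyperplane parallel to $P$. Finally, the identity $\cur{H_a}\pm\cur{P}=\cur{H}+k\cur{P}$ with $k\geq1$ forces $H_a=H$ and the plus sign. The family is locally finite because $T$ has locally finite mass.
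\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{convex}}]
After an affine change of variables, $L=0$ and $\Omega\subset\{t>0\}$. Suppose that $g\neq0$. After a reflection, one of the sets $\{g\geq1\}$, $\{g\leq-1\}$ has nonempty intersection $G$ with $\{s>0\}$. This $G$ is a minimizer in $\{s>0\}$ for $\Phi$ or for $\Phi(-\,\cdot)$. The set $S=(\partial G\cap\{s>0\})\cup H_0$, lifted to $\{0\leq\theta\leq\pi/2\}$, is closed and satisfies $(M_0)$. Let $a=\sup_S\theta\in(0,\pi/2]$, so that $G\subset\{0<\theta<a\}$.

By (T) and Lemma \ref{Touch}, some blow-down $G'$ of $G$ equals $\{\theta<a\}$ near $H_a$. On the other hand $G'\subset\mathcal{C}\times\R$, where $\mathcal{C}\subset\{t\geq0\}$ is the recession cone of $\overline\Omega$. So the closed convex cone $\mathcal{C}$ has interior points and contains $\{t=0\}$. Thus $\mathcal{C}=\{t\geq0\}$ and $\Omega$ is a half-space, a contradiction.
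\end{proof}

\section{Proof of Boundary Regularity}\label{Boundary}

Let $T$ be in standard position. By Proposition \ref{Cone}, after a rotation we have $\Theta^-=0$ and $\Theta^+=2\pi k$. We bring the two extremal sheets into the same region by setting
$$E^-=E,\qquad E^+=\tau^{-k}E,$$
$$a^-(\rho)=-\Theta^-(\rho),\qquad a^+(\rho)=\Theta^+(\rho)-2\pi k.$$
The functions $a^\pm$ are nonnegative and decrease to $0$ as $\rho\to0$. By (U1) and (U3),
\begin{equation}\label{Order}
E^+\subset E^-,\qquad\text{and in }\tB_\rho,\quad E^+\subset\{\theta<a^+(\rho)\},\quad E^-\supset\{\theta<-a^-(\rho)\}.
\end{equation}
Identify $W=\{|\theta|<\pi/4\}$ with $\{|s|<t\}$. For small $x'=(y,t)$ with $t>0$, let
$$u^+(x')=\sup\{s:(x',s)\in\partial E^+\cap W\},\qquad u^-(x')=\inf\{s:(x',s)\in\partial E^-\cap W\}.$$

\begin{lem}\label{Sheets}
Let $y_j\to0$ and $\rho_j\to0$. Let $E_j^\pm$ and $u_j^\pm$ be obtained from $E^\pm$ and $u^\pm$ by the change of variables $x\mapsto(x-(y_j,0,0))/\rho_j$. Assume that each of $\partial E_j^+$ and $\partial E_j^-$ contains points converging to a point of $H_0$. Then on any compact subset of $\{t>0\}$ and for $j$ large, $u_j^\pm$ are smooth, $E_j^\pm$ is the subgraph of $u_j^\pm$ near the graph, and $u_j^+\leq u_j^-$. Moreover $u_j^\pm\to0$ locally smoothly.
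\end{lem}
\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. By \eqref{Standard}, the rescaled integrands converge locally smoothly to $\Phi$ in $W$. So we may assume that $E_j^\pm$ converge in $W$ to $\Phi$-minimizers $E_\infty^\pm$. By \eqref{Order}, $E_\infty^+\subset\{s<0\}\subset E_\infty^-$ in $W$. Both boundaries meet $H_0$, so by Lemma \ref{Touch} both sets equal $\{s<0\}$ near $H_0$. By (F3), over a compact set and in a fixed strip $\{|s|<h\}$, the $E_j^\pm$ are subgraphs of functions that tend to zero smoothly. By \eqref{Order} these functions are ordered, $\partial E_j^+$ has no points above the strip, and $\partial E_j^-$ has none below it. Thus the functions are $u_j^\pm$.
\end{proof}

In the setting of the lemma, $u_j^\pm$ solve the same Euler-Lagrange equation, which has the form
\begin{equation}\label{EL}
\operatorname{tr}\big(\mathcal{A}_j(x',u,\nabla u)D^2u\big)=\mathcal{B}_j(x',u,\nabla u).
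\end{equation}
By \eqref{Standard}, on compact subsets of $\{t>0\}$ the function $\mathcal{B}_j$ and its derivatives are $O(\rho_j^\alpha)$, and $\mathcal{A}_j$ converges smoothly to the Hessian of $z\mapsto\Phi(-z,1)$. Subtracting the two equations, we see that $d_j=u_j^--u_j^+\geq0$ solves a linear equation
\begin{equation}\label{Linear}
\operatorname{tr}(A_jD^2d_j)+b_j\cdot\nabla d_j+c_jd_j=0.
\end{equation}
Here $A_j$ converges locally smoothly to a constant positive definite matrix $A_0$, and $b_j,c_j\to0$ locally smoothly.

\begin{proof}[{\bf Proof of Theorem \ref{reg}}]
Let $u_\rho^\pm=\rho^{-1}u^\pm(\rho\,\cdot)$, $d_\rho=u_\rho^--u_\rho^+$ and $\omega=a^++a^-$. By Proposition \ref{Cone}, Lemma \ref{Sheets} applies with $y_j=0$ to every sequence $\rho_j\to0$. Let $q=(0,\sigma)\in\R^{n-1}\times\R$. Below, $c$ and $C$ are positive constants independent of $\rho$.

\emph{Step 1: the gap decays.} We claim that for all small $\rho$,
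\begin{equation}\label{Key}
0\leq\omega(\sigma\rho)\leq(1-c)\,\omega(\rho)-c\,d_\rho(q)+C\rho^\alpha.
\end{equation}
Write $a^\pm=a^\pm(\rho)$ and $K'=\{|y|\leq1/2,\ \sigma/2\leq t\leq2\sigma\}$. By \eqref{Order}, the functions
$$v^+=t\tan a^+-u_\rho^+,\qquad v^-=u_\rho^-+t\tan a^-$$
are nonnegative in a fixed neighborhood of $K'$. By \eqref{EL}, each solves a uniformly elliptic linear equation with right side $O(\rho^\alpha)$. The Harnack inequality \cite[Theorems 9.20 and 9.22]{GT} gives
$$\eta^\pm:=\min_{K'}v^\pm\geq c\,v^\pm(q)-C\rho^\alpha.$$
Consider a point of $\partial E_\rho^+\cap K$. If it lies in $W$, then $x'\in K'$ and $s\leq u_\rho^+(x')$, so
$$\eta^+\leq t(\tan a^+-\tan\theta)\leq2t(a^+-\theta)\leq a^+-\theta.$$
Otherwise $\theta\leq-\pi/4$, and $\eta^+\leq a^+-\theta$ holds because $\eta^+\to0$ as $\rho\to0$. Lemma \ref{Hopf} now applies to $\partial E_\rho^+$, and symmetrically to $\partial E_\rho^-$. It yields
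$$a^\pm(\sigma\rho)\leq a^\pm(\rho)-c\,v^\pm(q)+C\rho^\alpha.$$
We add these two inequalities and use
$$v^+(q)+v^-(q)=\sigma(\tan a^++\tan a^-)+d_\rho(q)\geq\sigma\omega(\rho)+d_\rho(q).$$
This proves \eqref{Key}. Since $d_\rho(q)\geq0$ and $\omega$ is monotone, iterating \eqref{Key} gives $\omega(\rho)\leq C\rho^\beta$ for some $\beta\in(0,\alpha)$. Inserting this back into \eqref{Key}, we obtain
\begin{equation}\label{Decay}
d_\rho(q)\leq C\rho^\beta.
\end{equation}

\emph{Step 2: the gap vanishes somewhere.} We show that $d_\rho(q)=0$ for arbitrarily small $\rho$. Suppose not. By \eqref{Linear}, the Harnack inequality and Schauder estimates, any sequence $d_{\rho_j}/d_{\rho_j}(q)$ with $\rho_j\to0$ has a subsequence that converges locally uniformly in $\{t>0\}$. The limit is a positive solution $h$ of $\operatorname{tr}(A_0D^2h)=0$ with $h(q)=1$. The Harnack inequality and Hopf's barrier in the ball of radius $\sigma$ about $q$ give $h(\delta q)\geq c_0\delta$ for all $\delta\in(0,1)$, where $c_0>0$ depends only on $A_0$. Since $d_{\delta\rho}(q)=\delta^{-1}d_\rho(\delta q)$, we conclude that
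$$\liminf_{\rho\to0}\frac{d_{\delta\rho}(q)}{d_\rho(q)}\geq c_0\quad\text{for every }\delta\in(0,1).$$
Fix $\delta$ with $\delta^{\beta/2}<c_0$. Then $d_{\delta^j\rho_0}(q)\geq\delta^{j\beta/2}d_{\rho_0}(q)>0$ for some small $\rho_0$ and all $j$. This contradicts \eqref{Decay}.

\emph{Step 3: the common sheet is a graph over a half-ball.} Let $Z=\partial E^+\cap\partial E^-$. By Step 2, $Z$ has points arbitrarily close to the origin. By \eqref{Order}, $|\theta|\leq\omega(\rho)$ on $Z\cap\tB_\rho$. We claim that the following holds for every $(x',s)\in Z$ close enough to the origin: in the ball of radius $t/2$ about $x'$, the functions $u^+$ and $u^-$ agree and are smooth with gradient at most $1$, the sets $E^\pm$ lie locally below their graph, and $u^\pm(x')=s$.

Indeed, take any sequence $(y_j,t_j,s_j)\in Z$ that tends to the origin. Then $s_j/t_j\to0$, so Lemma \ref{Sheets} applies with $\rho_j=t_j$. It gives $u_j^+\leq u_j^-$. The definition of $u^\pm$ gives $u_j^-(0,1)\leq s_j/t_j\leq u_j^+(0,1)$. So $d_j(0,1)=0$. By the strong maximum principle for \eqref{Linear}, $d_j$ vanishes in the ball of radius $1/2$ about $(0,1)$ for $j$ large. The claim follows.

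By the claim, the projection of $Z$ to a small half-ball $\{|x'|<\rho_1,\ t>0\}$ is open. It is also relatively closed and nonempty, so it is the whole half-ball. Thus near the origin $Z$ is the graph of a smooth function $u$ on the half-ball, with $|\nabla u|\leq1$ and $|u|\leq t$. Let $M$ be the image of this graph in $B_1$, with the upward orientation. Near the origin $\partial\cur{M}=\cur{\Gamma_0}$, and $\cur{M}$ is a part of $T$ by (U2).

\emph{Step 4: conclusion.} We return to the original coordinates, in which $F$ is smooth and the boundary is $\Gamma$.

If $k=0$, then $Z=\partial E$, so $T=\cur{M}$ near the origin. Since $D\Psi(0)=I$, the hypersurface $M$ is there the graph of a Lipschitz function over a $C^{1,\alpha}$ domain, with $C^{1,\alpha}$ boundary values. This function solves a uniformly elliptic quasilinear equation in divergence form with smooth coefficients. Such solutions are $C^{1,\alpha}$ up to the boundary \cite{GG}, so (A) holds.

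If $k\geq1$, then $\partial E$ contains both $Z$ and $\tau^kZ$, so $2\cur{M}$ is a part of $T$. In a small ball, $T-\cur{M}$ is thus a minimizing cycle that has $\cur{M}$ as a part. It is the sum of the boundaries of nested minimizing sets $G_i$. By (F1), after shrinking the ball only finitely many $\partial G_i$ meet it, and all of these contain the origin. By Proposition \ref{Cone}, their blow-ups lie in $\{s=0\}$. By (F2) and (F3), they are smooth graphs near the origin. These graphs are ordered, have the same orientation, and touch at the origin, so they coincide by the strong maximum principle. Therefore $T-\cur{M}$ is a positive multiple of a smooth hypersurface $\Sigma$ that contains $M$, with the same orientation. This is (B).
\end{proof}

\begin{rem}
Suppose that $F=\Phi$, that $\Gamma$ is compact and connected, and that $T$ is a compactly supported minimizer in $\R^{n+1}$. Then (A) holds at every point of $\Gamma$. Indeed, (A) and (B) define complementary open subsets of $\Gamma$, and if (B) held everywhere then $\spt T$ would satisfy $(M_0)$, which fails at a maximum point of $|x|^2$. When $n=2$ there are no interior singularities \cite{SSA}. So every such solution of the anisotropic Plateau problem for a $C^{1,\alpha}$ Jordan curve in $\R^3$ is a compact embedded surface with boundary, and in particular has finite genus.
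\end{rem}

\begin{rem}
If $\partial T=m\cur{\Gamma}$ with $m\geq2$, then locally $T$ is a sum of $m$ parts with boundary $\cur{\Gamma}$, by White's decomposition \cite{W1}. Theorem \ref{reg} applies to each of them.
\end{rem}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, A characterization of the area integrand, \emph{Symposia Mathematica} XIV, Academic Press, 1974, 429--444.

\bibitem{DM} G. De Philippis and F. Maggi, Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law, \emph{Arch. Ration. Mech. Anal.} 216 (2015), 473--568.

\bibitem{DMYZ} W. Du, C. Mooney, Y. Yang and J. Zhu, A half-space Bernstein theorem for anisotropic minimal graphs, arXiv:2312.07519.

\bibitem{DS} F. Duzaar and K. Steffen, Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals, \emph{J. Reine Angew. Math.} 546 (2002), 73--138.

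\bibitem{EW} N. Edelen and Z. Wang, A Bernstein-type theorem for minimal graphs over convex domains, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 39 (2022), 749--760.

\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{GG} M. Giaquinta and E. Giusti, Global $C^{1,\alpha}$-regularity for second order quasilinear elliptic equations in divergence form, \emph{J. Reine Angew. Math.} 351 (1984), 55--65.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{H} R. Hardt, On boundary regularity for integral currents or flat chains modulo two minimizing the integral of an elliptic integrand, \emph{Comm. Partial Differential Equations} 2 (1977), 1163--1232.

\bibitem{HS} R. Hardt and L. Simon, Boundary regularity and embedded solutions for the oriented Plateau problem, \emph{Ann. of Math.} 110 (1979), 439--486.

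\bibitem{K} N. V. Krylov, Boundedly inhomogeneous elliptic and parabolic equations in a domain, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 47 (1983), 75--108.

\bibitem{L} F.-H. Lin, \emph{Regularity for a class of parametric obstacle problems}, Ph.D. thesis, University of Minnesota, 1985.

\bibitem{MY} C. Mooney and Y. Yang, The anisotropic Bernstein problem, \emph{Invent. Math.} 235 (2024), 211--232.

\bibitem{Mo} F. Morgan, The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing, \emph{Math. Ann.} 289 (1991), 341--354.

\bibitem{NR} M. Novack and R. Resende, Existence of flat blowups at boundary points of anisotropic minimizing hypercurrents, arXiv:2609.18838.

\bibitem{SSA} R. Schoen, L. Simon and F. J. Almgren, Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals, \emph{Acta Math.} 139 (1977), 217--265.

\bibitem{WWXZ} G. Wang, W. Wei, C. Xia and X. Zhang, A half-space Liouville theorem for anisotropic minimal graph with free boundary, arXiv:2601.15788.

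\bibitem{W1} B. White, Regularity of area-minimizing hypersurfaces at boundaries with multiplicity, \emph{Seminar on Minimal Submanifolds}, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 293--301.

\bibitem{W2} B. White, Half of Enneper's surface minimizes area, \emph{Geometric Analysis and the Calculus of Variations}, International Press, 1996, 361--368.

\bibitem{Y} Y. Yang, A halfspace theorem for global anisotropic perimeter minimizers, arXiv:2609.03916.

\end{thebibliography}

\end{document}
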